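\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\mc}{\mathcal}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\TV}{\operatorname{TV}}
\allowdisplaybreaks

\title{Optimal dimension reduction in $O(d\log d)$ steps of Kac's walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

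\begin{document}
\maketitle

\begin{abstract}
We show that one Kac walk of length $O(d\log d)$, followed by discarding all but $k$ coordinates, reduces dimension as well as a dense Gaussian matrix does, up to constant factors, for every $k\le d$.
\begin{itemize}
\item Any $n$ points in $\R^d$ are embedded with distortion $1\pm\epsilon$ into $O(\epsilon^{-2}\log n)$ dimensions, in time $O(d\log d)$ per point and with $O(1)$ additional memory. There is no restriction on $n$ or $\epsilon$. Earlier Johnson--Lindenstrauss (JL) transforms with this dimension and running time, including that of Jain, Pillai, Sah, Sawhney, and Smith [Ann.\ Appl.\ Probab., 2022], require $\log n\lesssim\sqrt d$.
\item The same map has the Restricted Isometry Property (RIP) with the optimal number of rows at every sparsity. More generally, it satisfies Gordon's theorem for arbitrary sets, with no logarithmic loss.
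\item These results hold for every distribution of angles that is not supported on multiples of $\pi/2$, and in particular for the fixed angle $\pi/4$.
\end{itemize}
The main ingredient is an uncertainty principle for the walk which remains valid for sets of linear size.
\end{abstract}

\section{Introduction}\label{sec:intro}
This paper gives a Johnson--Lindenstrauss (JL) transform that has optimal embedding dimension and can be applied in time $O(d\log d)$, whatever the number of points and the accuracy. The transform consists of running the Kac walk and keeping some of the coordinates.

\subsection{Fast Johnson--Lindenstrauss transforms}
Given $n$ vectors in $\R^d$, a suitable random linear map into $k=O(\epsilon^{-2}\log n)$ dimensions preserves all their norms up to a factor $1\pm\epsilon$ \cite{JL84}. As is customary, we call this dimension \emph{optimal}; a matching lower bound holds unless $\epsilon$ is very small \cite{LN17}. Applying a dense random matrix to a vector takes time of order $dk$. Ailon and Chazelle \cite{AC09} reduced this to $O(d\log d+\epsilon^{-2}\log^3n)$, and the dependence on $\epsilon$ in their analysis was later sharpened in \cite{FHL23}. Ailon and Liberty \cite{AL09} obtained time $O(d\log k)$ for $k\le d^{1/2-\gamma}$, with $\gamma>0$ fixed; see also Bamberger and Krahmer \cite{BK21}. The main theorem of Jain, Pillai, Sah, Sawhney, and Smith \cite{JPSSS22} achieves the optimal dimension in time
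\begin{equation}\label{eq:old}
O\big(d\log d+\min\{d\log n,\ \epsilon^{-2}(\log n)^2(\log\log n)^2(\log d)^3\}\big).
\end{equation}

None of these results gives time $O(d\log d)$ once $\log n$ is much larger than $\sqrt d$. For example, for fixed $\epsilon$, the bound \eqref{eq:old} exceeds $d^{3/2}$ when $\log n=d^{3/4}$, and it is quadratic when $\log n$ is proportional to $d$. In this range, time $O(d\log d)$ has been available only at the price of extra logarithmic factors in the dimension \cite{AL13,KW11}.

\subsection{The Restricted Isometry Property and Gordon's theorem}
A matrix $A$ has the \emph{Restricted Isometry Property (RIP) of order $s$ and level $\delta$} if $|\norm{Ax}_2^2-1|\le\delta$ for all $s$-sparse unit vectors $x$. For a Gaussian matrix, $O(\delta^{-2}s\log(ed/s))$ rows suffice. Fast constructions meet the same square-root barrier as above. Those of Ailon and Rauhut \cite{AR14} and of \cite{JPSSS22} match the Gaussian bound in time $O(d\log d)$ for $s$ up to about $\delta\sqrt d$, while subsampled Fourier matrices allow larger $s$ but lose logarithmic factors \cite{RV08,HR17}.

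Both problems are instances of embedding a set $X\subseteq\Sph$ of given \emph{Gaussian width}
\[w(X)=\E\sup_{x\in X}\ip gx,\qquad g\sim\mc N(0,I_d).\]
By Gordon's theorem \cite{Gor88}, a normalized $k\times d$ Gaussian matrix distorts norms on $X$ by $O((w(X)+1)/\sqrt k)$. Oymak, Recht, and Soltanolkotabi \cite{ORS18} proved a version for fast matrices which loses a factor $\log^4d$ in the number of rows. Recently, Sun and Xu \cite{SX26} reduced the loss to $\log^4(e+w(X)/\epsilon)$. For the special case of subspaces, fast embeddings are better understood; see \cite{CDDR24,Yan26}.

\subsection{The Kac walk and its variants}
For distinct $i,j\in[d]$, let $R_{i,j,\theta}$ be the rotation which replaces the coordinates $(x_i,x_j)$ by $(x_i\cos\theta-x_j\sin\theta,\ x_i\sin\theta+x_j\cos\theta)$ and fixes the others. We use the following family of walks from \cite{JPSSS22}.

\begin{definition}
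Let $q$ be a probability distribution on angles. The \emph{$q$-Kac walk of length $T$} is $Q_T=R_{i_T,j_T,\theta_T}\cdots R_{i_1,j_1,\theta_1}$, where each $(i_t,j_t)$ is a uniform ordered pair of distinct indices, each $\theta_t$ has law $q$, and all choices are independent. We call $q$ \emph{nondegenerate} if
\[\nu:=\E_{\theta\sim q}[\sin^2 2\theta]>0,\]
and \emph{symmetric} if it is invariant under $\theta\mapsto-\theta$ and $\theta\mapsto\theta+\pi/2$.
\end{definition}

Uniform angles give the \emph{Kac walk}, and the constant angle $\pi/4$ gives \emph{orthogonal repeated averaging} (ORA). Both are nondegenerate. A degenerate walk only produces signed permutation matrices.

The Kac walk was proposed for dimension reduction in \cite{AC09}, and ORA in \cite{AMT10}. The bound \eqref{eq:old} is attained by two Kac walks, each followed by a projection. For ORA, the bound in \cite{JPSSS22} has an extra factor $\log\log d$ in the first term and $\log d$ in the second. Chiclana \cite{Chi26} recently removed the factor $\log\log d$. That paper also shows that a single Kac walk of length $O(d\log d)$ suffices when $\log n$ is at most $\epsilon^{2/3}d^{1/3}$, up to logarithmic factors. Pillai, Smith, and Vaikuntanathan \cite{PSV26} analyzed a single walk through low-degree polynomials, obtaining length $O(d\log^3d)$ for fixed $\epsilon$ and polynomially many points. Whether these walks can pass the square-root barrier in $O(d\log d)$ steps was asked in \cite[Section~5]{JPSSS22}. We show that they can.

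\subsection{Main Results}
All of our embeddings are given by Algorithm~\ref{alg}.

\begin{algorithm}[ht]
\caption{Dimension reduction by one $q$-Kac walk}\label{alg}
Sample a $q$-Kac walk $Q_T$ and, independently, a uniform set $S\subseteq[d]$ of size $k$.\\
With $P_S$ denoting restriction to the coordinates in $S$, return $\Psi=\sqrt{d/k}\cdot P_SQ_T$.
\end{algorithm}

Given the list of rotations and the set $S$, one computes $\Psi x$ in place in time $O(T+d)$, with $O(1)$ additional memory. Our first result removes the second term of \eqref{eq:old} altogether.

\begin{theorem}\label{thm:JL}
For every nondegenerate $q$ there is a constant $C_q$ with the following property. Let $d\ge10$, $n\ge1$, $\epsilon,\eta\in(0,1/2)$, and suppose that
\[T\ge C_q\,d\log(d/\eta),\qquad C_q\,\epsilon^{-2}\log(n/\eta)\le k\le d.\]
Then, for every set $X\subseteq\R^d$ of size $n$, with probability at least $1-\eta$,
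\[(1-\epsilon)\norm x_2\le\norm{\Psi x}_2\le(1+\epsilon)\norm x_2\quad\text{for all }x\in X.\]
If $q$ is symmetric, the same holds with the fixed set $S=\{1,\dots,k\}$.
\end{theorem}

If $C_q\epsilon^{-2}\log(n/\eta)>d$, the identity map already has the desired dimension. To our knowledge, no transform of any kind was previously known to achieve dimension $O(\epsilon^{-2}\log n)$ in time $O(d\log d)$ for all $n$, even for fixed $\epsilon$. Theorem~\ref{thm:JL} is a special case of the following form of Gordon's theorem.

\begin{theorem}\label{thm:gordon}
For every nondegenerate $q$ there is a constant $C_q$ with the following property. Let $d\ge10$, $k\in[d]$, $\eta\in(0,1/2)$, and $T\ge C_qd\log(d/\eta)$. Then, for every nonempty $X\subseteq\Sph$, with probability at least $1-\eta$,
\[\sup_{x\in X}\big|\norm{\Psi x}_2-1\big|\le C_q\,\frac{w(X)+\sqrt{\log(1/\eta)}}{\sqrt k}.\]
If $q$ is symmetric, the same holds with $S=\{1,\dots,k\}$.
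\end{theorem}

\begin{corollary}\label{cor:RIP}
In the setting of Theorem~\ref{thm:gordon}, let $s\in[d]$ and $\delta\in(0,1)$. If
\[k\ge C_q'\,\delta^{-2}\big(s\log(ed/s)+\log(1/\eta)\big),\]
where $C_q'$ depends only on $q$, then $\Psi$ has the RIP of order $s$ and level $\delta$ with probability at least $1-\eta$.
\end{corollary}

\begin{remark}
The length of the walk is optimal up to the constant. If $k\le d/4$ and the walk never selects coordinate $i$, then $\norm{\Psi e_i}_2$ is either $0$ or at least $2$. A given coordinate is missed with probability $(1-2/d)^T$, and by coupon collecting some coordinate is missed with probability $1-o(1)$ when $T\le\frac13d\log d$. Thus $X=\{e_1,\dots,e_d\}$ requires $T=\Omega(d\log(d/\eta))$. This lower bound concerns only Algorithm~\ref{alg}: when $k=d^{o(1)}$, the transform of \cite{AL09} is faster. The constants given by our proof are very large.
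\end{remark}

These results rest on an uncertainty principle: after $O(d\log d)$ steps, no sparse vector is mapped to a nearly sparse one. Write $\norm A_{m,s}$ for the largest operator norm of a submatrix of $A$ with at most $m$ rows and at most $s$ columns. Throughout the paper, $\beta=10^{-5}$.

\begin{definition}
An orthogonal $d\times d$ matrix $U$ is \emph{$K$-spreading} if $\norm U_{s,s}\le K(s/d)^{2\beta}$ for all $s\in[d]$.
\end{definition}

\begin{theorem}\label{thm:UP}
For every nondegenerate $q$ there is a constant $C_q$ such that, for $d\ge10$ and $T\ge C_qd\log d$, the matrix $Q_T$ is $C_q$-spreading with probability at least $1-d^{-1/50}$.
\end{theorem}

\subsection{Techniques}
The first stage of the argument in \cite{JPSSS22} bounds the entries of $Q_T$ and then applies the RIP theorem for bounded orthogonal matrices, which loses logarithmic factors. We do not use that theorem. Instead, we cut the walk into pieces and insert independent random signed permutations between them. This changes the law of the product only by a signed permutation of its rows, because each piece is invariant in law under conjugation by signed permutations. The same invariance is exploited by Chiclana \cite{Chi26}.

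We prove Theorem~\ref{thm:UP} by induction on the sparsity. Suppose that $\norm U_{r,r}$ is small, and let $s=Lr$, where $L$ is a small power of $d/r$. We attach to each side of $U$ a short walk $V$, of length only $O(d\log(d/r))$. Such a walk may leave many coordinates untouched, so it satisfies no uncertainty principle by itself. However, its $s\times s$ submatrices have small \emph{Frobenius} norm. It follows that, as $x$ ranges over the $s$-sparse unit vectors, the large coordinates of $Vx$ can be approximately described with far fewer than $r$ bits. The induction hypothesis handles the $r$ largest coordinates of $Vx$, and the short description permits a union bound for the others. Each round decreases $\log(d/r)$ by a constant factor, so the lengths of the short walks sum to $O(d\log d)$.

We then show that a bounded number of spreading matrices, separated by random signed permutations, send every unit vector to a subgaussian random vector. Sampling the coordinates of such a vector gives the same concentration as a Gaussian projection.

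Several ingredients are borrowed. Treating the largest coordinates by a uniform bound and the others by random signs is the idea of \cite{AL13,KW11}, and flattening vectors by iteration appears in \cite{AL09,AR14}. The short description comes from Maurey's empirical method, which was brought to the RIP by Rudelson and Vershynin \cite{RV08}. The induction is similar in spirit to the spread boosting of Guruswami, Lee, and Razborov \cite{GLR10}. Moment recursions for ORA were used in \cite{JPSSS22}. The passage from single vectors to arbitrary sets follows \cite{Sch06,LMPV17}.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation, basic properties of the walk, and concentration inequalities. Section~\ref{sec:UP} proves Theorem~\ref{thm:UP}, and Section~\ref{sec:embed} deduces the embedding results. Section~\ref{sec:open} lists some questions. A moment computation is deferred to Appendix~\ref{app}.

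\section{Preliminaries}\label{sec:prelim}
\subsection{Sparse vectors and submatrices}
For $s\in[d]$, put
\[\ell(s)=\log(ed/s),\qquad\omega(s)=\sqrt{s\ell(s)/d}.\]
Then $\ell(s)\ge1$ is decreasing, $s\ell(s)$ is increasing, and $\binom ds\le e^{s\ell(s)}$. For $x\in\R^d$, let $x_1^*\ge\dots\ge x_d^*$ be the absolute values of its coordinates. Write $x=x^{\le s}+x^{>s}$, where $x^{\le s}$ retains the $s$ coordinates of largest absolute value, with ties broken by index. We use the norm $\norm x_{(s)}=\norm{x^{\le s}}_2$ and the inequality
\begin{equation}\label{eq:tail}
\norm{x^{>s}}_\infty\le x_s^*\le\norm x_{(s)}/\sqrt s.
\end{equation}
The submatrix of $A$ with rows $J$ and columns $I$ is denoted $A_{J,I}$. Note that $\norm A_{m,s}=\norm{A^\top}_{s,m}$ is the supremum of $\norm{Ax}_{(m)}$ over $s$-sparse unit vectors $x$.

Taking a $1/2$-net of size at most $5^s$ in the unit sphere of each $s$-dimensional coordinate subspace, we obtain a set $\mc N_s$ of $s$-sparse unit vectors such that, for every seminorm $f$,
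\begin{equation}\label{eq:net}
|\mc N_s|\le e^{3s\ell(s)},\qquad\sup\{f(x):x\text{ is an $s$-sparse unit vector}\}\le2\max_{x\in\mc N_s}f(x).
\end{equation}

The letter $D$ always denotes a diagonal matrix of independent uniform signs $\xi_1,\dots,\xi_d$. The letter $\Sigma$ denotes a uniform signed permutation matrix, so that $\Sigma e_j=\xi_je_{\pi(j)}$ with $\pi$ a uniform permutation independent of the signs. Primes and subscripts indicate independent copies, which are also independent of all walks.

\subsection{Symmetries and moments of the walk}
\begin{lemma}\label{lem:insert}
Let $W_1,\dots,W_m$ be independent $q$-Kac walks of total length $T$. Let $G_1,\dots,G_m$ be random signed permutation matrices, with any joint law, independent of the walks. Then $G_mW_m\cdots G_1W_1$ has the same law as $(G_m\cdots G_1)Q_T$, where $Q_T$ is independent of the $G_i$.
\end{lemma}
\begin{proof}
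If $Ge_j=\xi_je_{\pi(j)}$ for all $j$, then $GR_{i,j,\theta}G^{-1}$ equals $R_{\pi(i),\pi(j),\theta}$ when $\xi_i=\xi_j$, and $R_{\pi(j),\pi(i),\theta}$ otherwise. Thus conjugation by $G$ permutes the ordered pairs, and so preserves the law of a walk. Condition on the $G_i$, and put $H_0=I_d$ and $H_i=G_i\cdots G_1$. The walks $W_i'=H_{i-1}^{-1}W_iH_{i-1}$ have the same joint law as the $W_i$, and $G_mW_m\cdots G_1W_1=H_mW_m'\cdots W_1'$.
\end{proof}

For a matrix $A$, let $F(A)=\sum_{i,j}A_{ij}^4$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:moments}
Let $q$ be nondegenerate and $d\ge2$.
\begin{enumerate}
\item For all $t\ge0$, we have $\E F(Q_t)\le3+de^{-\nu t/d}$ and $\operatorname{Var}F(Q_t)\le512t$.
\item For $t\ge6\nu^{-1}d\log d$, we have $\Prob[\max_{i,j}|(Q_t)_{ij}|>d^{-1/8}]\le61d^{-1/4}$.
\end{enumerate}
\end{lemma}

The following result is needed only to replace the random set $S$ by $\{1,\dots,k\}$.

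\begin{lemma}[{\cite[Lemma~2.4]{JPSSS22}}]\label{lem:sym}
Let $q$ be symmetric, $d\ge10$, and $T\ge d\log d$. Let $\Sigma^+$ and $D^+$ be $\Sigma$ and $D$ conditioned to have determinant $1$. Then, for an absolute constant $C$,
\[\TV(Q_T,\Sigma^+Q_TD^+)\le\frac{2de^{-T/(d-1)}}{1-de^{-T/(d-1)}}+C\bigg(d^{1/2}e^{-T/(6d)}+(d!)^{1/2}\Big(\frac{\sqrt5-1}2\Big)^{T/2}\bigg).\]
\end{lemma}

\subsection{Random signs and random permutations}
We use two standard facts. The first is convex concentration \cite[Theorem~6.10]{BLM13}: if $f:\R^d\to\R$ is convex and $\Lambda$-Lipschitz, and $\xi$ is uniform on $\{\pm1\}^d$, then
\begin{equation}\label{eq:convex}
\Prob\big[f(\xi)>\E f(\xi)+\Lambda\sqrt{8p}\big]\le e^{-p}\qquad(p\ge0).
\end{equation}
The second is a consequence of the negative association of a uniform permutation $\pi$ \cite{JP83}. If $a\in\R^d$, and the functions $f_1,\dots,f_d\ge0$ are all nondecreasing or all nonincreasing on $\{a_1,\dots,a_d\}$, then
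\begin{equation}\label{eq:NA}
\E\prod_jf_j(a_{\pi(j)})\le\prod_j\E f_j(a_{\pi(j)}).
\end{equation}

\begin{lemma}\label{lem:top}
Let $Z$ be a random vector in $\R^d$, with possibly dependent coordinates, such that $\Prob[|Z_i|>u]\le2e^{-u^2/(2\sigma_i^2)}$ for all $i$ and $u>0$. Then $\E\norm Z_{(s)}^2\le8\ell(s)\norm\sigma_{(s)}^2$.
\end{lemma}
\begin{proof}
Let $J$ index the $s$ largest $\sigma_i$, and put $a=\norm\sigma_{(s)}^2/s$ and $\tau=2a\log(d/s)$. We have
\[\norm Z_{(s)}^2\le\sum_{i\in J}Z_i^2+s\tau+\sum_{i\notin J}(Z_i^2-\tau)_+.\]
Integrating the tail bound gives $\E Z_i^2\le4\sigma_i^2$. For $i\notin J$ we have $\sigma_i^2\le a$, so $\E(Z_i^2-\tau)_+\le4ae^{-\tau/(2a)}=4as/d$. The total is at most $(8+2\log(d/s))as$.
\end{proof}

\begin{lemma}\label{lem:signs}
Let $U$ be orthogonal, $v\in\R^d$, $s\in[d]$, and $\sigma_i^2=\sum_jU_{ij}^2v_j^2$. With probability at least $1-e^{-p}$,
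\[\norm{UDv}_{(s)}\le3\sqrt{\ell(s)}\,\norm\sigma_{(s)}+3\sqrt p\,\norm v_\infty.\]
Moreover, $\norm\sigma_{(s)}\le\norm U_{s,1}\norm v_2$.
\end{lemma}
\begin{proof}
By Hoeffding's inequality, Lemma~\ref{lem:top} applies to $Z=UDv$. The function $\xi\mapsto\norm{UDv}_{(s)}$ is convex and $\norm v_\infty$-Lipschitz, so the first claim follows from \eqref{eq:convex}. For the second, if $|J|=s$ then $\sum_{i\in J}\sigma_i^2=\sum_jv_j^2\sum_{i\in J}U_{ij}^2\le\norm v_2^2\norm U_{s,1}^2$.
\end{proof}

\section{An Uncertainty Principle for the Kac Walk: Proof of Theorem~\ref{thm:UP}}\label{sec:UP}
Fix a sufficiently large absolute constant $L_0$. We call a triple of positive integers $(r,L,s)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
s=Lr,\qquad L\ge\max\{L_0,\ell(r)\},\qquad L^{100}\le s\le dL^{-100}.
\end{equation}
In the next two subsections we fix an admissible triple. We call an orthogonal matrix $V$ \emph{diffuse} if
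\[\norm{V_{J,I}}_F^2\le sL^{-12}\quad\text{whenever }|I|=|J|=s.\]
The transpose of a diffuse matrix is diffuse.

\subsection{Diffuse matrices from fourth moments}
\begin{proposition}\label{prop:diffuse}
Let $A,B$ be orthogonal matrices with $F(A),F(B)\le sL^{-100}$. Then $A\Sigma B$ is diffuse with probability at least $1-3e^{-\sqrt s}$.
\end{proposition}
\begin{proof}
Put $\delta=L^{-14}$, so that $s/d\le\delta^7$, $F(A),F(B)\le\delta^7s$, and $\delta s\ge\sqrt s$. For sets $I,J$ of size $s$ and $m\in[d]$, let
\[a_m^J=\sum_{i\in J}A_{im}^2,\qquad b_m^I=\sum_{j\in I}B_{mj}^2.\]
Each of the vectors $a^J,b^I$ has entries in $[0,1]$ which sum to $s$, and hence has Euclidean norm at most $\sqrt s$.

We first show that the sets $\{m:b_m^I>\delta\}$ are nearly covered by the members of a small family. The matrix $W=(B_{mj}^2)$ satisfies $b^I=W\mathbf 1_I$ and $\norm W_F^2=F(B)$. Let $H$ be the span of its left singular vectors with singular value greater than $\delta^2$. Then $\dim H\le\delta^3s$, and $b^I$ is within $\delta^2\sqrt s$ of its projection onto $H$. The ball of radius $\sqrt s$ in $H$ has a $\delta^2\sqrt s$-net of size at most $(3/\delta^2)^{\delta^3s}\le e^{\delta s/2}$. To each point $z$ of this net associate the set $\Gamma_z=\{m:z_m>\delta/2\}$, which has size at most $4s/\delta^2$. For every $I$ there is a net point $z$ with $\norm{b^I-z}_2\le2\delta^2\sqrt s$, and then
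\begin{equation}\label{eq:container}
\big|\{m:b_m^I>\delta\}\setminus\Gamma_z\big|\le\frac{4\delta^4s}{(\delta/2)^2}\le\delta s.
\end{equation}
The same construction applied to $A^\top$ gives a family of sets $\Gamma'_{z'}$ with the same properties for the vectors $a^J$.

Next we expose the permutation $\pi$. With $N=\lceil\delta s\rceil$, each pair $z,z'$ satisfies
\[\Prob\big[|\pi(\Gamma_z)\cap\Gamma'_{z'}|\ge N\big]\le\binom{|\Gamma_z|}N\Big(\frac{|\Gamma'_{z'}|}d\Big)^N\le\Big(\frac{16es}{\delta^5d}\Big)^N\le e^{-2\delta s}.\]
There are at most $e^{\delta s}$ pairs. So, with probability at least $1-e^{-\delta s}$, all these intersections have size at most $\delta s$. Fix such a $\pi$. Given $I$ and $J$, partition $[d]$ into
\[E_1=\{m:b_m^I\le\delta\},\qquad E_2=\{m\notin E_1:a_{\pi(m)}^J\le\delta\},\qquad E_3=[d]\setminus(E_1\cup E_2).\]
By \eqref{eq:container} and its analogue for $a^J$, we have $|E_3|\le3\delta s$. Write
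\[(A\Sigma B)_{J,I}=M_1+M_2+M_3,\qquad M_h=A_{J,[d]}\Big(\sum_{m\in E_h}\xi_me_{\pi(m)}e_m^\top\Big)B_{[d],I}.\]
The matrix $M_3$ has operator norm at most $1$ and rank at most $|E_3|$, so $\norm{M_3}_F^2\le3\delta s$.

Finally we expose the signs. For $h=1,2$,
\[\E\norm{M_h}_F^2=\sum_{m\in E_h}a_{\pi(m)}^Jb_m^I\le\delta s.\]
The outer factors of $M_h$ have operator norm at most $1$. Discarding one of them shows that, for every $\xi\in\R^d$,
\[\norm{M_1}_F^2\le\sum_{m\in E_1}\xi_m^2b_m^I\le\delta\norm\xi_2^2,\qquad\norm{M_2}_F^2\le\sum_{m\in E_2}\xi_m^2a_{\pi(m)}^J\le\delta\norm\xi_2^2.\]
As $M_h$ is linear in $\xi$, the functions $\norm{M_1}_F$ and $\norm{M_2}_F$ are convex and $\sqrt\delta$-Lipschitz. Apply \eqref{eq:convex} with $p=3s\ell(s)\le3sL$, and take a union bound over the at most $e^{2s\ell(s)}$ pairs $(I,J)$. With probability at least $1-2e^{-s}$, every pair satisfies
\[\norm{(A\Sigma B)_{J,I}}_F\le2\big(\sqrt{\delta s}+\sqrt{24\delta sL}\big)+\sqrt{3\delta s}\le14\sqrt{sL^{-13}}\le\sqrt{sL^{-12}}.\qedhere\]
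\end{proof}

\subsection{Passing from sparsity \texorpdfstring{$r$ to sparsity $s$}{r to sparsity s}}
The net $\mc N_s$ is too large for a union bound against probabilities of order $e^{-r}$. The next lemma shows that its image under a diffuse matrix is approximated by a much smaller set.

\begin{lemma}\label{lem:cover}
Let $V$ be diffuse. There is a set $\mc M\subseteq\mc N_s$ with $|\mc M|\le\exp(6r/L^2)$ such that for every $x\in\mc N_s$, some $\bar x\in\mc M$ satisfies $\norm{V(x-\bar x)}_{(s)}\le5L^{-3/2}$.
\end{lemma}
\begin{proof}
Let $h=L^4/\sqrt s$, and let $x\in\mc N_s$ be supported in a set $I$ of size $s$. Round each coordinate of $x$ independently to an adjacent multiple of $h$, preserving its mean, and call the result $x'$. Then $x'$ is supported in $I$ and $\E\norm{x'}_1=\norm x_1\le\sqrt s$. By Hoeffding's inequality, $V(x'-x)$ satisfies the hypothesis of Lemma~\ref{lem:top} with $\sigma_i^2=(h^2/4)\sum_{j\in I}V_{ij}^2$. Since $V$ is diffuse, $\norm\sigma_{(s)}^2\le L^{-4}/4$. Since $\ell(s)\le L$, it follows that $\E\norm{V(x'-x)}_{(s)}^2\le2L^{-3}$. By Markov's inequality, we may fix for each $x$ a vector $x'\in h\mathbb Z^d$ with
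\[\norm{x'}_1\le3\sqrt s,\qquad\norm{V(x'-x)}_{(s)}^2\le6L^{-3}.\]
The integer vector $x'/h$ has $\ell_1$ norm at most $N=\lfloor3s/L^4\rfloor$. The number of such vectors is at most $\binom{2d+N}N\le(3ed/N)^N$, and the logarithm of this is at most
\[\frac{3s}{L^4}\big(\ell(s)+4\log L\big)\le\frac{6s}{L^3}=\frac{6r}{L^2}.\]
Let $\mc M$ contain one element of each nonempty fiber of the map $x\mapsto x'$. The claim follows from the triangle inequality, as $2\sqrt6\le5$.
\end{proof}

\begin{proposition}\label{prop:upgrade}
Let $U$ be orthogonal, let $V$ be diffuse, and let $r\le m\le d$. With probability at least $1-2e^{-\sqrt s}$,
\[\norm{UDV}_{m,s}\le100\big(\sqrt{\ell(r)}\,\norm U_{m,r}+L^{-1}\big).\]
\end{proposition}
\begin{proof}
Put $\rho=\sqrt{\ell(r)}\,\norm U_{m,r}$. This bounds both $\norm U_{m,r}$ and $\sqrt{\ell(m)}\,\norm U_{m,1}$. Take $\mc M$ and the map $x\mapsto\bar x$ from Lemma~\ref{lem:cover}; they do not depend on $D$.

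First let $y=V\bar x$ with $\bar x\in\mc M$. For every choice of signs, $Dy^{\le r}$ is $r$-sparse and has norm at most $1$, so $\norm{UDy^{\le r}}_{(m)}\le\rho$. Also $\norm{y^{>r}}_\infty\le r^{-1/2}$ by \eqref{eq:tail}. Apply Lemma~\ref{lem:signs} to $y^{>r}$ with $p=7r/L^2$. With probability at least $1-e^{-r/L^2}$, all $\bar x\in\mc M$ satisfy
\begin{equation}\label{eq:coarse}
\norm{UDV\bar x}_{(m)}\le4\rho+3\sqrt7/L.
\end{equation}

Now let $y=V(x-\bar x)$ with $x\in\mc N_s$. Then $\norm y_2\le2$, $\norm{y^{\le s}}_2\le5L^{-3/2}$, and $\norm{y^{>s}}_\infty\le5L^{-3/2}/\sqrt s$. Apply Lemma~\ref{lem:signs} to $y^{>s}$ with $p=4s\ell(s)\le4sL$. With probability at least $1-e^{-s}$, all $x\in\mc N_s$ satisfy
\begin{equation}\label{eq:fine}
\norm{UDV(x-\bar x)}_{(m)}\le5L^{-3/2}+6\rho+30/L.
\end{equation}
Adding \eqref{eq:coarse} and \eqref{eq:fine} and using \eqref{eq:net} gives $\norm{UDV}_{m,s}\le20\rho+86/L$. The probability is as claimed because $r/L^2=s/L^3\ge\sqrt s$.
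\end{proof}

\begin{corollary}\label{cor:twosided}
Let $U$ be orthogonal and let $V,V'$ be diffuse. With probability at least $1-4e^{-\sqrt s}$,
\[\norm{V'D'UDV}_{s,s}\le2\cdot10^4\,\ell(r)\big(\norm U_{r,r}+L^{-1}\big).\]
\end{corollary}
\begin{proof}
Let $U'=UDV$. Proposition~\ref{prop:upgrade} with $m=r$ gives $\norm{U'}_{r,s}\le100(\sqrt{\ell(r)}\norm U_{r,r}+L^{-1})$. Condition on $D$, and apply the proposition with $m=s$ to $U'^\top$ and $V'^\top$. After transposing, this gives $\norm{V'D'U'}_{s,s}\le100(\sqrt{\ell(r)}\norm{U'}_{r,s}+L^{-1})$.
\end{proof}

\subsection{Induction on the sparsity}
\begin{proof}[Proof of Theorem~\ref{thm:UP}]
Every orthogonal matrix is $d^{2\beta}$-spreading, so we may assume that $d$ is sufficiently large in terms of $q$. Let $c=10^{-4}$, and let $b_*$ be a sufficiently large absolute constant. Put $s_0=\lceil d^{1/16}\rceil$ and $b_j=d/s_j$. As long as $b_j\ge b_*$, define
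\[L_j=\lfloor b_j^c\rfloor,\qquad s_{j+1}=L_js_j,\qquad t_j=\lceil3\nu^{-1}d\log b_j\rceil.\]
Let $j_*$ be the first index with $b_{j_*}<b_*$. We choose $b_*\ge4$ large enough that, for $j<j_*$,
\begin{equation}\label{eq:bstar}
L_j\ge\max\{L_0,b_j^{c/2}\},\qquad4\cdot10^4\log(eb_j)\le L_j^{c/2}.
\end{equation}
Since also $L_j^{100}\le d^{1/100}\le s_{j+1}$ and $L_j^{101}\le b_j$, the triple $(s_j,L_j,s_{j+1})$ is admissible. Moreover, $\log b_{j+1}\le(1-c/2)\log b_j$, so
\begin{equation}\label{eq:geom}
j_*=O(\log\log d),\qquad\sum_{j<j_*}t_j=O(\nu^{-1}d\log d).
\end{equation}

We first check that a walk of length $t_j$ is likely to satisfy the hypothesis of Proposition~\ref{prop:diffuse}. Put $f_j=s_jb_j^{-1/100}$, so that $d^{1/20}\le f_j\le s_{j+1}L_j^{-100}$. We claim that
\begin{equation}\label{eq:short}
\Prob[F(Q_{t_j})>f_j]\le4d^{-1/20}.
\end{equation}
By Lemma~\ref{lem:moments}, $\E F(Q_{t_j})\le3+s_jb_j^{-2}\le(3d^{-1/20}+b_j^{-1})f_j$. If $b_j\ge d^{1/10}$, then \eqref{eq:short} follows from Markov's inequality. Otherwise $f_j\ge d^{0.89}$, the mean is at most $f_j/2$, and Chebyshev's inequality bounds the probability by $2048\,t_j/f_j^2\le d^{-1/20}$.

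Let $T_j=6\nu^{-1}d\log d+4\sum_{i<j}t_i$. We prove by induction on $j\le j_*$ that
\begin{equation}\label{eq:induct}
\Prob\big[\norm{Q_T}_{s_j,s_j}>b_j^{-c/2}\big]\le20(j+1)d^{-1/20}\qquad\text{for every integer }T\ge T_j.
\end{equation}
For $j=0$, use the second part of Lemma~\ref{lem:moments}: if all entries are at most $d^{-1/8}$ in absolute value, then $\norm{Q_T}_{s_0,s_0}\le s_0d^{-1/8}\le2d^{-1/16}\le b_0^{-c/2}$.

Suppose that \eqref{eq:induct} holds for some $j<j_*$, and let $T\ge T_{j+1}$. Take independent walks $A,B,A',B'$ of length $t_j$ and $U$ of length $T-4t_j\ge T_j$. Signed permutations of the rows do not affect $\norm\cdot_{s,s}$. So, by Lemma~\ref{lem:insert}, $\norm{Q_T}_{s_{j+1},s_{j+1}}$ has the same law as
\[Y=\norm{(A'\Sigma'B')\,D'UD\,(A\Sigma B)}_{s_{j+1},s_{j+1}}.\]
Apply \eqref{eq:induct} to $U$ and \eqref{eq:short} to the four short walks. Conditionally on the walks, apply Proposition~\ref{prop:diffuse} to $\Sigma$ and $\Sigma'$, and then Corollary~\ref{cor:twosided} to $D$ and $D'$. Outside an event of probability at most
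\[20(j+1)d^{-1/20}+16d^{-1/20}+10e^{-\sqrt{s_0}}\le20(j+2)d^{-1/20},\]
we obtain, using \eqref{eq:bstar},
\[Y\le2\cdot10^4\log(eb_j)\big(b_j^{-c/2}+L_j^{-1}\big)\le L_j^{c/2}b_j^{-c/2}=b_{j+1}^{-c/2}.\]
This proves \eqref{eq:induct}.

By \eqref{eq:geom}, $T_{j_*}=O(\nu^{-1}d\log d)$. Fix $T\ge T_{j_*}$. Then \eqref{eq:induct} applies to this same $T$ for every $j$. So, with probability at least $1-20(j_*+1)^2d^{-1/20}\ge1-d^{-1/50}$, we have $\norm{Q_T}_{s_j,s_j}\le b_j^{-c/2}$ for all $j\le j_*$.

Assume this, and let $s\in[d]$. If $s\le s_{j_*}$, take the least $j$ with $s\le s_j$. Then $b_j\ge(d/s)^{1/2}$, because $b_0\ge d^{1/2}$, and $b_j\ge b_{j-1}^{1/2}$ for $j\ge1$. Hence $\norm{Q_T}_{s,s}\le(s/d)^{c/4}$. If $s>s_{j_*}$, then $\norm{Q_T}_{s,s}\le1\le(b_*s/d)^{c/4}$. Since $2\beta\le c/4$, the theorem follows.
\end{proof}

\section{Optimal Embeddings From One Walk: Proof of Theorems~\ref{thm:JL} and~\ref{thm:gordon}}\label{sec:embed}
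In this section $K\ge1$, and $C$ denotes a constant which depends only on $K$ and may change from line to line.

\begin{definition}
A vector $u\in\R^d$ is \emph{$K$-flat} if $u_i^*\le K\sqrt{\ell(i)/d}$ for all $i\in[d]$. A random orthogonal matrix $R$ is \emph{$K$-subgaussian} if
\[\Prob\big[|\ip{Rx}z|>K\sqrt{p/d}\big]\le2e^{-p}\qquad\text{for all }x,z\in\Sph\text{ and }p\ge0.\]
\end{definition}

The second property is preserved by taking mixtures, and by multiplying on either side by orthogonal matrices independent of $R$. To prove a tail bound of this form, it suffices to prove it for $p\ge1$ with $Ce^{-p}$ on the right side, since this affects only the constant in front of $\sqrt p$.

\subsection{Flat vectors and a contraction estimate}
\begin{lemma}\label{lem:flat}
Let $u$ be $K$-flat, $z\in\Sph$, and $p\ge0$, and let $S\subseteq[d]$ be a uniform set of size $k$. Each of the following holds with probability at least $1-2e^{-p}$:
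\[|\ip{\Sigma u}z|\le C\sqrt{p/d},\qquad\Big|\frac dk\norm{P_Su}_2^2-\norm u_2^2\Big|\le C\big(\sqrt{p/k}+p/k\big).\]
\end{lemma}
\begin{proof}
Let $Y_j=\sqrt d\,|u_{\pi(j)}|$ for a uniform permutation $\pi$. By flatness,
\[\E e^{Y_j^2/(2K^2)}\le\frac1d\sum_{i=1}^d(ed/i)^{1/2}\le2\sqrt e.\]
By the standard characterizations of subgaussian and subexponential variables \cite[Sections~2.5 and~2.7]{Ver18}, we have $\E\cosh(\lambda Y_j)\le e^{C\lambda^2}$ for all $\lambda$, and $\E e^{\lambda(Y_j^2-\E Y_j^2)}\le e^{C\lambda^2}$ for $|\lambda|\le1/C$. Here $\E Y_j^2=\norm u_2^2$. Now $\sqrt d\,\ip{\Sigma u}z$ has the law of $\sum_j\xi_jz_jY_j$, and $d\norm{P_Su}_2^2$ has the law of $\sum_{j\le k}Y_j^2$. In the respective ranges of $\lambda$, \eqref{eq:NA} gives
\[\E e^{\lambda\sqrt d\ip{\Sigma u}z}=\E\prod_j\cosh(\lambda z_jY_j)\le e^{C\lambda^2},\qquad\E e^{\lambda(d\norm{P_Su}_2^2-k\norm u_2^2)}\le e^{Ck\lambda^2}.\]
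Both claims follow from Markov's inequality on optimizing $\lambda$.
\end{proof}

For $s\in[d]$, put $p_s=s(s/d)^{2\beta}$.

\begin{lemma}\label{lem:contract}
Let $U$ be $K$-spreading, $x\in\Sph$, and $s\in[d]$. With probability at least $1-2e^{-p_s}$,
\[\norm{U\Sigma x}_{(s)}\le5\omega(s)+C(s/d)^\beta\norm x_{(s)}.\]
\end{lemma}
\begin{proof}
Put $\alpha=s/d$, $\rho=K\alpha^{2\beta}$, $a=\norm x_{(s)}$, and $v=x^{>s}$. We always have $\norm{U\Sigma x^{\le s}}_{(s)}\le\rho a$.

Let $\sigma_i^2=\sum_jU_{i,\pi(j)}^2v_j^2$. For a set $J$ of size $s$, write
\[Y_J=\sum_{i\in J}\sigma_i^2=\sum_jg_{\pi(j)}v_j^2,\qquad\text{where }g_m=\sum_{i\in J}U_{im}^2\le\rho^2.\]
Then $\E Y_J\le\alpha$, and by \eqref{eq:tail} each term $g_{\pi(j)}v_j^2$ lies in $[0,b]$, where $b=\rho^2a^2/s$. From \eqref{eq:NA} and the inequality $e^y\le1+2y$ on $[0,1]$, we get $\E e^{Y_J/b}\le e^{2\alpha/b}$. Therefore $\Prob[Y_J>2\alpha+2bs\ell(s)]\le e^{-2s\ell(s)}$. By a union bound over $J$, with probability at least $1-e^{-s}$,
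\[\norm\sigma_{(s)}^2\le2\alpha+2\rho^2a^2\ell(s).\]
Fix such a $\pi$, and apply Lemma~\ref{lem:signs} to the orthogonal matrix $(U_{i,\pi(j)})_{i,j}$ with $p=p_s$. With probability at least $1-e^{-p_s}$,
\[\norm{U\Sigma v}_{(s)}\le5\omega(s)+5\ell(s)\rho a+3\alpha^\beta a.\]
The lemma follows because $\ell(s)\alpha^\beta=\alpha^\beta\log(e/\alpha)$ is bounded by an absolute constant.
\end{proof}

\subsection{Subgaussianity}
Let $M=1/(2\beta)$, which is an integer.

\begin{proposition}\label{prop:subg}
If $U_0,\dots,U_{M+1}$ are fixed $K$-spreading matrices, then
\[R=\Sigma_{M+1}U_{M+1}\Sigma_MU_M\cdots\Sigma_0U_0\]
is $C$-subgaussian.
\end{proposition}
\begin{proof}
Fix $x,z\in\Sph$. Since $|\ip{Rx}z|\le1$, it suffices to consider $1\le p\le d$. Put $x_0=U_0x$, $x_i=U_i\Sigma_{i-1}x_{i-1}$, and $y=x_M$, so that $Rx=\Sigma_{M+1}U_{M+1}\Sigma_My$. For a fixed $s$, apply Lemma~\ref{lem:contract} $M$ times in succession. With probability at least $1-2Me^{-p_s}$,
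\begin{equation}\label{eq:profile}
\norm y_{(s)}\le C\omega(s)+C(s/d)^{\beta M}\le C\omega(s).
\end{equation}
Let $t=\lceil d(p/d)^{1/(1+2\beta)}\rceil$, so that $p\le t\le d$ and $p\le p_t\le4p$. For $s=2^it\le d$ we have $p_s\ge2^ip$. Hence \eqref{eq:profile} holds for all such $s$, $i\ge0$, with probability at least $1-4Me^{-p}$. Condition on a vector $y$ with this property.

For each $j\in[t,d]$, one of these values of $s$ lies in $(j/2,j]$. Then \eqref{eq:tail} gives $y_j^*\le C\sqrt{\ell(s)/d}\le C\sqrt{2\ell(j)/d}$. Thus $y^{>t}$ is $C$-flat. By Lemma~\ref{lem:flat}, applied to $\Sigma_M$ conditionally on $\Sigma_{M+1}$, with probability at least $1-2e^{-p}$,
\[|\ip{\Sigma_{M+1}U_{M+1}\Sigma_My^{>t}}z|\le C\sqrt{p/d}.\]

It remains to treat $v=U_{M+1}\Sigma_My^{\le t}$. For every value of $\Sigma_M$, the spreading property and \eqref{eq:profile} give
\[\norm v_{(t)}\le K(t/d)^{2\beta}\cdot C\omega(t)\le C(t/d)^{1/2+\beta}=C\sqrt{p_t/d}\le C\sqrt{p/d}.\]
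By Cauchy--Schwarz, $|\ip{\Sigma_{M+1}v^{\le t}}z|\le\norm v_{(t)}$. Given $v$ and the permutation underlying $\Sigma_{M+1}$, the quantity $\ip{\Sigma_{M+1}v^{>t}}z$ is a Rademacher sum of variance at most $\norm v_{(t)}^2/t$. By Hoeffding's inequality, its absolute value is at most $\sqrt{2p/t}\,\norm v_{(t)}\le\sqrt2\,\norm v_{(t)}$ with probability at least $1-2e^{-p}$.

Altogether, $|\ip{Rx}z|\le C\sqrt{p/d}$ with probability at least $1-(4M+4)e^{-p}$.
\end{proof}

\begin{theorem}\label{thm:subg}
For every nondegenerate $q$ there is a constant $C_q$ such that, for $d\ge10$, $\eta\in(0,1/2)$, and $T\ge C_qd\log(d/\eta)$, the matrix $\Sigma Q_T$ is within total variation distance $\eta$ of a $C_q$-subgaussian random orthogonal matrix.
\end{theorem}
\begin{proof}
Every random orthogonal matrix is $\sqrt{2d}$-subgaussian, so we may assume that $d\ge(M+2)^{100}$. Let $K$ be the constant of Theorem~\ref{thm:UP}, and put $N=\lceil100\log(1/\eta)/\log d\rceil$ and $m=N(M+2)$. If $C_q$ is large enough, there are independent walks $W_1,\dots,W_m$ of total length $T$, each of length at least $Kd\log d$. By Lemma~\ref{lem:insert}, $\Sigma Q_T$ has the law of
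\[R=\Sigma_mW_m\cdots\Sigma_1W_1.\]
Divide the walks into $N$ groups of $M+2$ consecutive ones. Let $\mc E$ be the event that all the walks in some group are $K$-spreading. By Theorem~\ref{thm:UP} and independence,
\[\Prob[\mc E^c]\le\big((M+2)d^{-1/50}\big)^N\le d^{-N/100}\le\eta.\]
Condition on any values of the walks for which $\mc E$ holds. By Proposition~\ref{prop:subg}, the part of the product belonging to the first such group is $C$-subgaussian. The remaining factors are orthogonal and independent of it, so $R$ is conditionally $C$-subgaussian. Averaging shows that the law of $R$ given $\mc E$ is $C$-subgaussian.
\end{proof}

\subsection{JL-optimality and RIP-optimality}
We use the tail form of generic chaining \cite[Theorem~3.2]{Dir15}, combined with Talagrand's majorizing measure theorem \cite{Tal87}.

\begin{theorem}\label{thm:chain}
Let $X\subseteq\Sph$, and let $(Z_x)_{x\in X}$ be a process with continuous paths such that $\Prob[|Z_x-Z_y|>\Lambda\sqrt p\,\norm{x-y}_2]\le2e^{-p}$ for all $x,y\in X$ and $p\ge0$. Then, for every $p\ge1$, with probability at least $1-e^{-p}$,
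\[\sup_{x,y\in X}|Z_x-Z_y|\le C_0\Lambda\big(w(X)+\sqrt p\big),\]
where $C_0$ is an absolute constant.
\end{theorem}

\begin{proposition}\label{prop:sample}
Let $R$ be $K$-subgaussian, let $S$ be an independent uniform set of size $k$, and put $\Phi=\sqrt{d/k}\,P_SR$. For every nonempty $X\subseteq\Sph$ and $p\ge1$, with probability at least $1-5e^{-p}$,
\[\sup_{x\in X}\big|\norm{\Phi x}_2-1\big|\le C\big(w(X)+\sqrt p\big)/\sqrt k.\]
\end{proposition}
\begin{proof}
We begin with one unit vector $x$, and put $y=Rx$. By \eqref{eq:net}, $\norm y_{(s)}\le2\max_{z\in\mc N_s}|\ip yz|$. A union bound over $z$ and $s$ shows that, with probability at least $1-2e^{-p}\sum_{s\ge1}e^{-s}\ge1-2e^{-p}$,
\[\norm y_{(s)}^2\le4K^2\big(4s\ell(s)+p\big)/d\qquad\text{for all }s\in[d].\]
Fix such a $y$. Let $t$ be the largest $s\in[d]$ with $s\ell(s)\le p$; if there is none, put $t=0$ and $y^{\le0}=0$. Then $\norm{y^{\le t}}_2^2\le20K^2p/d$. For $s>t$ we have $(y_s^*)^2\le20K^2\ell(s)/d$, so $u=y^{>t}$ is $5K$-flat. Moreover,
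\[\Big|\frac dk\norm{P_Sy}_2^2-1\Big|\le\Big|\frac dk\norm{P_Su}_2^2-\norm u_2^2\Big|+\frac dk\norm{y^{\le t}}_2^2.\]
By Lemma~\ref{lem:flat}, there is $C_1=C_1(K)\ge1$ such that, for all $x\in\Sph$ and $p\ge1$,
\begin{equation}\label{eq:single}
\Prob\big[|\norm{\Phi x}_2^2-1|>\gamma\big]\le4e^{-p},\qquad\text{where }\gamma=C_1\big(\sqrt{p/k}+p/k\big).
\end{equation}
Put $Z_x=\norm{\Phi x}_2-1$. By \eqref{eq:single}, with probability at least $1-4e^{-p}$,
\begin{equation}\label{eq:point}
|Z_x|\le\min\{\gamma,\sqrt\gamma\}\le C\sqrt{p/k}.
\end{equation}

Next we bound the increments. Since $Z_x=Z_{-x}$, consider unit vectors $x\ne\pm x'$. Let $e$ and $f$ be the unit vectors in the directions of $x-x'$ and $x+x'$; they are orthogonal. If $\gamma>3/4$, then $1+\gamma\le Cp/k$, and \eqref{eq:single} applied to $e$ gives
\[|Z_x-Z_{x'}|\le\norm{x-x'}_2\norm{\Phi e}_2\le C\sqrt{p/k}\,\norm{x-x'}_2.\]
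If $\gamma\le3/4$, then $\gamma\le C\sqrt{p/k}$. Applying \eqref{eq:single} to $x$ and to $(e\pm f)/\sqrt2$ gives $\norm{\Phi x}_2\ge1/2$ and $|\ip{\Phi e}{\Phi f}|\le\gamma$, so that
\[|Z_x-Z_{x'}|=\frac{|\ip{\Phi(x-x')}{\Phi(x+x')}|}{\norm{\Phi x}_2+\norm{\Phi x'}_2}\le4\gamma\norm{x-x'}_2\le C\sqrt{p/k}\,\norm{x-x'}_2.\]
In either case the bound fails with probability at most $12e^{-p}$. Hence Theorem~\ref{thm:chain} applies with $\Lambda=C/\sqrt k$. Combining it with \eqref{eq:point} at one point of $X$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gordon}]
Up to the order and signs of its rows, $P_S\Sigma Q_T$ equals $P_{\pi^{-1}(S)}Q_T$. The set $\pi^{-1}(S)$ is uniform and independent of $Q_T$. Therefore the process $(\norm{\Psi x}_2)_{x}$ has the same law as $(\sqrt{d/k}\,\norm{P_S\Sigma Q_Tx}_2)_x$. Apply Theorem~\ref{thm:subg} with $\eta/4$ in place of $\eta$, and then Proposition~\ref{prop:sample} with $p=\log(20/\eta)$. This proves the stated bound with probability at least $1-\eta/2$.

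Now suppose that $q$ is symmetric. For $C_q$ large enough, Lemma~\ref{lem:sym} gives $\TV(Q_T,\Sigma^+Q_TD^+)\le\eta/4$. The law of $\Sigma^+Q_TD^+$ is unchanged by left multiplication by an independent copy of $\Sigma^+$. The triangle inequality therefore gives $\TV(Q_T,\Sigma^+Q_T)\le\eta/2$. The first $k$ rows of $\Sigma^+Q_T$ are, up to order and signs, a uniform set of $k$ rows of $Q_T$. So the result for $S=\{1,\dots,k\}$ follows from the previous paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:JL} and Corollary~\ref{cor:RIP}]
A set of at most $n$ unit vectors has Gaussian width at most $\sqrt{2\log n}$. Theorem~\ref{thm:JL} follows by applying Theorem~\ref{thm:gordon} to the normalized nonzero elements of $X$.

The set of $s$-sparse unit vectors has Gaussian width $\E\norm g_{(s)}\le\sqrt{8s\ell(s)}$, by Lemma~\ref{lem:top}. Under the hypothesis of Corollary~\ref{cor:RIP}, Theorem~\ref{thm:gordon} gives $|\norm{\Psi x}_2-1|\le\delta/3$ on this set, and hence $|\norm{\Psi x}_2^2-1|\le\delta$.
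\end{proof}

\section{Open Problems}\label{sec:open}
Our argument determines the order of the required length of the walk, but gives no useful value for the constant. What is the smallest $C$ for which $Cd\log d$ steps suffice in Theorem~\ref{thm:JL}, and does it depend on $k$? It would also be interesting to know whether the distortion in Theorem~\ref{thm:gordon} can be bounded with the same leading constant as for Gaussian matrices. Finally, our induction has about $\log\log d$ rounds, and it is affordable because the later rounds use short walks. It does not decide whether a bounded number of Hadamard matrices separated by random signs, as studied in \cite{AR14,SX26}, satisfies Gordon's theorem without logarithmic loss.

\appendix
\section{Proof of Lemma~\ref{lem:moments}}\label{app}
\begin{proof}
Let $x$ be a unit vector, and let $x'$ be its image under one step of the walk. Condition on the unordered pair $\{i,j\}$. Since $R_{j,i,\theta}=R_{i,j,-\theta}$, terms that are odd in $\theta$ have mean zero. Using $\E[\cos^2\theta\sin^2\theta]=\nu/4$, the binomial theorem gives
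\begin{align*}
\E\big[\norm{x'}_4^4-\norm x_4^4\,\big|\,\{i,j\}\big]&=-\frac\nu2(x_i^4+x_j^4)+3\nu x_i^2x_j^2,\\
\E\big[\norm{x'}_6^6-\norm x_6^6\,\big|\,\{i,j\}\big]&=-\frac{3\nu}4(x_i^6+x_j^6)+\frac{15\nu}4(x_i^4x_j^2+x_i^2x_j^4).
\end{align*}
We average over the pair, using $\sum_{i\ne j}x_i^2x_j^2\le1-1/d$ and $\sum_{i\ne j}x_i^4x_j^2\le\norm x_4^4$. For a fixed unit vector $x_0$, the quantities $m_h(t)=\E\norm{Q_tx_0}_h^h$ then satisfy
\[m_4(t+1)\le\Big(1-\frac\nu d\Big)m_4(t)+\frac{3\nu}{d^2},\qquad m_6(t+1)\le\Big(1-\frac\nu d\Big)m_6(t)+\frac{15\nu}{d^2}m_4(t).\]
The first recursion gives $m_4(t)\le e^{-\nu t/d}+3/d$. Summing over $x_0=e_1,\dots,e_d$ proves the bound on $\E F(Q_t)$.

Let $t_*=\lceil\nu^{-1}d\log d\rceil$. For $t\ge t_*$ we have $m_4(t)\le4/d$. Since $m_6(t_*)\le1$, the second recursion gives, for $t\ge3t_*$,
\[m_6(t)\le e^{-\nu(t-t_*)/d}+60/d^2\le61/d^2.\]
Thus $\E\sum_{i,j}(Q_t)_{ij}^6\le61/d$. As $3t_*\le6\nu^{-1}d\log d$, the second part of the lemma follows from Markov's inequality.

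It remains to bound the variance. Let $A$ and $B$ be two products of $t$ plane rotations which differ in one factor. Then $A-B$ has rank at most $4$ and operator norm at most $2$, so its trace norm is at most $8$. With $\circ$ denoting the entrywise product,
\[F(A)-F(B)=\big\langle A-B,\ A\circ A\circ A+A\circ A\circ B+A\circ B\circ B+B\circ B\circ B\big\rangle.\]
Each entrywise product is a submatrix of a tensor product of orthogonal matrices, and so has operator norm at most $1$. Hence $|F(A)-F(B)|\le32$. The Efron--Stein inequality \cite[Theorem~3.1]{BLM13} now gives $\operatorname{Var}F(Q_t)\le32^2t/2=512t$.
\end{proof}

\end{document}
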